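\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\TO}{\mathrm{Top}/\mathrm{O}}
\newcommand{\sm}{\setminus}

\title{Exotic smoothings and covers of prescribed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
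Let $M$ be a closed hyperbolic manifold of dimension at least $6$ with cubulable fundamental group, for example an arithmetic manifold of simplest type. We show that $M$ has covers of every sufficiently large degree on which the lifts of \emph{all} smooth structures of $M$ carry metrics with any prescribed pinching around $-1$. In particular, every exotic smoothing of $M$ is negatively curved on a finite cover where it is still exotic. The key input is a general position theorem for Sylow subgroups of profinite completions. It also sharpens Agol's theorem: a non-trivial torsion-free hyperbolic cubulable group has a special subgroup of every sufficiently large index. As applications, we answer a question of Bustamante, Reyes and Riolo on towers of covers, and we determine which primes must divide the degree of a stably parallelizable cover.
\end{abstract}

\maketitle

\section{Introduction}

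A closed hyperbolic manifold $M$ of dimension $n\geq 5$ is determined by its fundamental group, up to isometry among hyperbolic manifolds and up to homeomorphism among all closed aspherical manifolds \cite{FJ2}. Its smooth structure is not. The concordance classes of smoothings of $M$ form a finite abelian group $[M,\TO]$, assembled from the cohomology of $M$ with coefficients in the homotopy groups of $\TO$ \cite{KS}.

Farrell and Jones \cite{FJ1} discovered that some exotic smoothings carry negative curvature: this holds for the connected sum of $M$ with an exotic sphere when the injectivity radius is large. Ontaneda \cite{On} and Farrell--Jones--Ontaneda \cite{FJO} found further examples by twisting $M$ along a totally geodesic submanifold with a wide, trivial tubular neighborhood. These constructions reach special elements of $[M,\TO]$, and they leave open the question of which smoothings can be negatively curved.

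All of them need room, which is gained by passing to a finite cover. The difficulty is that finite covers destroy torsion. Indeed, if $\pi_1(M)$ is cubulable then every smoothing of $M$ becomes standard on some finite cover (Lemma \ref{lem:good}). One therefore has to find negative curvature on a cover that loses no information. We show that this is possible for all smoothings at once.

\begin{theoremalpha}\label{thm:A}
Let $M$ be a closed hyperbolic $n$-manifold with $n\geq 6$ and cubulable fundamental group, and let $\epsilon>0$. For every sufficiently large integer $d$ there is a connected $d$-sheeted cover $M'\to M$ with the following property. The lift to $M'$ of every smooth structure on the topological manifold $M$ admits a Riemannian metric with sectional curvatures in $[-1-\epsilon,-1]$.
\end{theoremalpha}

Here a group is \emph{cubulable} if it acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex. The theorem applies to all closed arithmetic manifolds of simplest type \cite{BHW}, and to non-arithmetic hybrids such as those of \cite[Section 3.2]{BRR}. Let $m_n$ be the product of the orders of the groups $\pi_j(\TO)$ for $j\leq n$. If $d$ is prime to $m_n$ then $[M,\TO]$ injects into $[M',\TO]$, and we obtain the following.

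\begin{corollary}\label{cor:exotic}
Let $M$ and $\epsilon$ be as in Theorem \ref{thm:A}, and let $N$ be any closed smooth manifold that is homotopy equivalent but not diffeomorphic to $M$. For every sufficiently large $d$ prime to $m_n$, the manifold $N$ has a $d$-sheeted cover $N'$ such that:
\begin{enumerate}
\item $N'$ has a Riemannian metric with sectional curvatures in $[-1-\epsilon,-1]$; and
\item $N'$ is not diffeomorphic to a hyperbolic manifold.
\end{enumerate}
\end{corollary}

For small $\epsilon$ the manifold $N$ itself has no such metric \cite{Be}, so a cover is necessary. We do not decide whether $N$ itself always has some metric of negative curvature.

\subsection{Special subgroups of prescribed index}
A group is \emph{compact special} if it is the fundamental group of a compact special cube complex in the sense of Haglund and Wise \cite{HW}. Such a group embeds in a right-angled Artin group. By Agol's theorem \cite{Ag}, a hyperbolic cubulable group has a compact special subgroup of finite index. The construction gives no control on the primes dividing that index, so it may kill all the torsion invariants of interest here. The method behind Theorem \ref{thm:A} shows that the index can be prescribed.

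\begin{theoremalpha}\label{thm:B}
A non-trivial torsion-free hyperbolic cubulable group has a compact special subgroup of index $d$ for every sufficiently large integer $d$.
\end{theoremalpha}

For instance, every closed hyperbolic $3$-manifold has covers of every large degree whose fundamental groups embed in right-angled Artin groups. Hyperbolicity is needed, since every subgroup of odd index in the Klein bottle group is again a Klein bottle group. It is also necessary to change the cube complex, since a one-sided hyperplane has a one-sided elevation in every cover of odd degree.

\subsection{Applications to characteristic classes}
Sullivan \cite{Su} proved that every closed hyperbolic manifold has a stably parallelizable finite cover. Bustamante, Reyes and Riolo \cite{BRR} built many orientable hyperbolic manifolds that are not stably parallelizable. They asked whether some orientable example has a tower of covers, with injectivity radius tending to infinity, in which no cover is stably parallelizable \cite[Question 1.6]{BRR}. It turns out that every example does.

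\begin{theoremalpha}\label{thm:C}
Let $M$ be a closed hyperbolic manifold.
\begin{enumerate}
\item For every prime $\ell$, there is a tower $(M_i)_{i\geq1}$ of finite covers of $M$, of degrees prime to $\ell$, whose injectivity radius tends to infinity.
\item If $\pi_1(M)$ is cubulable and $m\geq1$, there is such a tower with all degrees prime to $m$ and with every $M_i\to M_1$ regular.
\end{enumerate}
If $M$ is not stably parallelizable then, for suitable $\ell$ or $m$, no $M_i$ is stably parallelizable.
\end{theoremalpha}

Part (1) is elementary, while part (2) relies on Theorem \ref{thm:B}. In the opposite direction, we obtain a form of Sullivan's theorem that involves only the necessary primes.

\begin{theoremalpha}\label{thm:D}
Let $M$ be a closed hyperbolic manifold with cubulable fundamental group, and let $e$ be the order of the class of $TM$ in $\wt{KO}(M)$. The degree of a stably parallelizable cover of $M$ is divisible by every prime factor of $e$. Conversely, there is $k$ such that every sufficiently large multiple of $e^k$ is the degree of a connected stably parallelizable cover.
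\end{theoremalpha}

\subsection{Sylow subgroups of profinite completions}
Covers of degree prime to $\ell$ come from open subgroups of the profinite completion $\wh\G$ that contain a Sylow $\ell$-subgroup $S$. To control these covers we must understand how $S$ meets the closures of quasiconvex subgroups. We write $\ov A$ for the closure in $\wh\G$ of a set $A\subset\G$. A \emph{product set} is a finite union of sets $g_0Q_1g_1\cdots Q_kg_k$, with $g_i\in\G$ and $Q_i$ quasiconvex subgroups. It is \emph{thin} if all the $Q_i$ have infinite index.

\begin{theoremalpha}\label{thm:E}
Let $\G$ be a torsion-free hyperbolic cubulable group, and let $S<\wh\G$ be a closed pro-$\ell$ subgroup. Let $H_1,H_2<\G$ be quasiconvex subgroups of height at most $h$, where $h\geq 1$.
\begin{enumerate}
\item If $S\cap\ov{H_1}\neq1$ and $S\cap\ov{H_2}\neq1$, then $H_1\cap H_2\neq1$.
\item If $g\in\G$ and $a\in S\cap\ov{H_1}\,g\,\ov{H_2}$, then $a^j\in\ov{H_1}\cup\ov{H_2}$ for some $1\leq j\leq h$.
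\item If $A$ is a thin product set, then $x^{-1}Sx\cap\ov A\subset\{1\}$ for some $x\in\G$.
\end{enumerate}
\end{theoremalpha}

The other theorems follow from this one along these lines. By (1), only boundedly many hyperplanes of a cubulation have a stabilizer whose closure meets $S$ non-trivially. By (2), all the other hyperplanes behave, in a deep cover of degree prime to $\ell$, as they do in a fixed regular special cover $X_0$. Discarding the exceptional ones gives a special cubulation, and a hierarchy along which every smoothing is standard. We then insert a long neck, cut from a cover of $X_0$, at each stage of the hierarchy. This does not change the degree modulo $\ell$, and it gives the room needed to carry a pinched metric up the hierarchy. Finally, we connect the covers obtained for different primes.

\subsection{Related work}
The earlier negatively curved exotic smoothings of locally symmetric spaces are connected sums with exotic spheres or twists along totally geodesic submanifolds. See \cite{FJ1,On,FJO}, and \cite{BT,BB} for more recent examples. The exotic pairs of \cite[Corollary 1.4]{BRR} come from strict hyperbolization and are not homeomorphic to locally symmetric spaces. In Theorem \ref{thm:A} the smoothing is arbitrary, and it need not be dual to any submanifold.

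We borrow several ideas. Lemma \ref{lem:flex} is a version of the slow interpolation of metrics of Farrell and Jones \cite{FJ1}. Cutting two manifolds along a common hypersurface and regluing them goes back to Gromov and Piatetski-Shapiro \cite{GPS}. Controlling the intersections of hyperplanes by separability follows \cite{HW,HW2,BRR}. The geometric part of Lemma \ref{lem:cycle} is an HNN form of Gitik's ping-pong argument \cite{Gi}. Wilton and Zalesskii \cite{WZ} studied pro-$\ell$ subgroups of $\wh\G$ and showed that the finitely generated ones are free pro-$\ell$. Theorem \ref{thm:E} concerns the position of these subgroups rather than their isomorphism type. We use Agol's theorem throughout and do not reprove it.

\subsection*{Organization of the paper}
In Section \ref{sec:prelim} we recall facts about cubulable groups and introduce the grafting of covers. In Section \ref{sec:special}, assuming Theorem \ref{thm:E}, we construct covers of degree prime to $\ell$ and prove Theorem \ref{thm:B}. Section \ref{sec:smooth} contains the proof of Theorem \ref{thm:A}. In Section \ref{sec:app} we deduce Corollary \ref{cor:exotic} and Theorems \ref{thm:C} and \ref{thm:D}. Theorem \ref{thm:E} is proved in Section \ref{sec:sylow}, which depends only on Section \ref{sub:facts}.

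\section{Cube complexes and grafting}\label{sec:prelim}

In this section we fix notation and describe the operation that we use to assemble covers. Throughout, $\G$ is a torsion-free hyperbolic cubulable group. A property holds for \emph{sufficiently deep} subgroups if it holds for all finite index normal subgroups of $\G$ contained in a fixed one.

\subsection{Hyperbolic cubulable groups}\label{sub:facts}
We use the following known results.
\begin{enumerate}
\item[(F1)] Quasiconvex subgroups of $\G$ are separable \cite{Ag,HW}, and so are product sets \cite[Theorem 1.1]{Mi}. Finite index subgroups of a quasiconvex subgroup $Q$ are quasiconvex, so $\ov Q\cong\wh Q$.
\item[(F2)] The group $\G$ is good, meaning that $\wh\G$ and $\G$ have the same cohomology with finite coefficients, and $\wh\G$ is torsion-free \cite[Proposition 3.2]{WZ}.
\item[(F3)] A quasiconvex subgroup $H$ has finite height and finite width \cite{GMRS,HrW}. The \emph{height} is the largest number of distinct cosets $xH$ such that the groups $xHx^{-1}$ have infinite intersection. The \emph{width} is the largest number for which they have pairwise infinite intersections.
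\end{enumerate}

\begin{lemma}\label{lem:good}
Let $T$ be a connected infinite loop space with finitely many non-zero homotopy groups, all finite. If $\G_0$ is sufficiently deep, then every pointed map $B\G\to T$ factors up to homotopy through $B(\G/\G_0)$.
\end{lemma}

\begin{proof}
Let $E$ be the cohomology theory of $T$. By (F2) and the five lemma applied along the Postnikov tower, $\varinjlim E^*(B(\G/\G_0))\to E^*(B\G)$ is an isomorphism. The group $E^0(B\G)$ is finite.
\end{proof}

We also need the usual estimate for broken geodesics.

\begin{lemma}\label{lem:broken}
Let $x_0,\dots,x_{s+1}$ be points of a $\delta$-hyperbolic geodesic space. Suppose that $(x_{j-1}|x_{j+1})_{x_j}\leq\kappa$ for $1\leq j\leq s$, and that $d(x_j,x_{j+1})>4(\kappa+\delta)$ for $1\leq j\leq s-1$. Then
\[ d(x_0,x_{s+1})\geq\sum_{j=0}^s d(x_j,x_{j+1})-2s(\kappa+\delta), \]
and $[x_0,x_{s+1}]$ lies in a neighborhood of $\bigcup_j[x_j,x_{j+1}]$ whose size depends only on $\kappa$ and $\delta$.
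\end{lemma}

\begin{proof}
Induction on $j$ with the four-point inequality gives $(x_0|x_{j+1})_{x_j}\leq\kappa+\delta$, hence the displayed bound. Combining this with the same estimate from the other end gives $(x_0|x_{s+1})_{x_j}\leq\kappa+2\delta$. So $[x_0,x_{s+1}]$ passes near every $x_j$.
\end{proof}

\subsection{Walls}
From now until Section \ref{sec:sylow} we assume that $\G$ is not free. Let $\G$ act properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex $\wt X$, and put $X=\wt X/\G$. The hyperplanes of $\wt X$ are called \emph{walls}. After passing to the essential core \cite{CS}, we may assume that every half-space $\hs$ satisfies $\gamma\hs\subsetneq\hs$ for some $\gamma\in\G$. The stabilizer $H_W$ of a wall $W$ is then quasiconvex of infinite index.

Some wall has infinite stabilizer. Otherwise, cutting a special cover of $X$ along its hyperplanes would show that $\G$ is virtually free, hence free. We fix such a wall $W_0$.

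We use the combinatorial metric, and we let $\delta$ be its hyperbolicity constant. The distance $d(W,W')$ is the distance between the carriers of $W$ and $W'$. It equals the number of walls separating them, and a shortest path between the carriers crosses exactly these walls. By cocompactness, for every $r$,
\begin{equation}\label{eq:cosets}
\{\gamma\in\G: d(W,\gamma W')\leq r\}\ \text{ is a finite union of double cosets }H_WgH_{W'}.
\end{equation}

\begin{definition}\label{def:clean}
A finite index normal subgroup $\G_0<\G$ is \emph{$R$-clean} if the following hold for all walls $W,W'$ and all $\gamma\in\G_0$.
\begin{enumerate}
\item[(a)] If $d(W,\gamma W)\leq R$, then $\gamma$ preserves both half-spaces of $W$.
\item[(b)] If $d(W,W')\leq R$ and $W$ does not cross $W'$, then $W$ does not cross $\gamma W'$.
\item[(c)] The image of $W$ does not separate $\wt X/\G_0$.
\item[(d)] If $\gamma\neq1$, then $\gamma$ moves every vertex by more than $4\delta$.
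\end{enumerate}
\end{definition}

By (a), the hyperplanes of any cover of $\wt X/\G_0$ are embedded and two-sided. Such a hyperplane $V$ defines a class $[V]\in H^1(-;\Z)$, which is zero if $V$ separates and primitive otherwise. The transfer sends the class of an elevation of $V$ of degree $k$ to $k[V]$. In particular, elevations of non-separating hyperplanes are non-separating.

\begin{lemma}
For every $R$, all sufficiently deep subgroups are $R$-clean.
\end{lemma}

\begin{proof}
Conditions (a), (b) and (d) say that $\G_0$ avoids finitely many product sets not containing $1$. They follow from (F1).

For (c), let $\G_*$ satisfy (a), and choose $\gamma\in\G_*$ with $\gamma\hs\subsetneq\hs$, where $\hs$ is a half-space of $W$. An edge path from a vertex $x$ to $\gamma x$ crosses the family $\langle\gamma\rangle W$ algebraically once. The other walls of $\G W$ that it crosses are finitely many walls $g_iW$ with $g_i\notin\langle\gamma\rangle H_W$. By (F1), some finite index normal subgroup $N<\G_*$ has $g_i\notin N\langle\gamma\rangle H_W$ for all $i$. The image of $W$ in $\wt X/N\langle\gamma\rangle$ is then non-separating, and so are its elevations. There are finitely many orbits of walls, so (c) follows.
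\end{proof}

\subsection{Grafting}\label{sub:graft}
Fix an $R$-clean subgroup $\G_0$, and put $X_0=\wt X/\G_0$ and $D=\G/\G_0$. We regard $X_0\to X$ as a principal $D$-bundle. The degree of a cover always means its degree over $X$.

A union $V$ of hyperplanes of a finite cover $Y\to X$ is \emph{$r$-spaced} if, in the universal cover of each component of $Y$, distinct walls over $V$ are at distance greater than $r$. A \emph{marking} of $Y$ relative to $\G_0$ is a non-empty $0$-spaced union $V$ of hyperplanes, together with a map $s\colon V\to X_0$ over $X$. It is \emph{wrapped} if $s$ is injective on no component of $V$.

A \emph{neck} for $(V,s)$ is a finite cover $Z\to X_0$ containing a $0$-spaced copy of $V$ on which the covering map is $s$. We require that $V$ meets every component of $Z$ and separates none. To \emph{graft} $Z$ to $Y$, cut both along $V$ and glue each side of $V$ in $Y$ to the opposite side in $Z$. The result is a cover $Y\#_VZ$ of $X$, of degree $\deg Y+\deg Z$, containing two copies of $V$ called the \emph{seams}. It is connected if $Y$ is connected. It is also connected if $Z$ is connected and $V$ meets every component of $Y$.

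Let $V_0\subset X_0$ be the image of $W_0$. A \emph{root} of a cover $Z\to X_0$ is a hyperplane that maps isomorphically to $V_0$.

\begin{lemma}\label{lem:neck}
Let $(V,s)$ be a marking with $V$ connected, and let $r\geq0$. Let $W$ be a wall with $V=W/C$, where $C<\G_0\cap H_W$ and $s$ is induced by $W\subset\wt X$.
\begin{enumerate}
\item There is a connected neck $Z$ in which $V$ is $r$-spaced and which has the following property. If two walls $W_1,W_2$ cross $W$ and $d(W_1,\gamma W_2)\leq R$ for some $\gamma\in\pi_1(Z)$, then this inequality holds for some $\gamma\in C$.
\item If the marking is wrapped, there is a connected neck $Z$ in which $V$ is $r$-spaced, and which has a root $V'$ at distance greater than $r$ from $V$ such that $Z\sm(V\cup V')$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\pi_1(Z)=CN$ with $N<\G_0$ sufficiently deep. The set of $\gamma\notin C$ with $d(W,\gamma W)\leq r$ is a finite union of double cosets $CgC$ with $g\notin C$. Since $C$ is separable, $CN$ avoids it. Thus $V$ embeds in $Z$ and is $r$-spaced.

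There are finitely many $C$-orbits of walls crossing $W$. For two representatives, let $B=\{\gamma:d(W_1,\gamma W_2)\leq R\}$. If $B\cap C=\emptyset$, then the product set $CB$ does not contain $1$. So $N$ avoids $CB$, and $CN$ avoids $B$.

(2) The limit sets of $W$ and $W_0$ are nowhere dense in $\partial\G$. Hence there is $g\in\G_0$ such that $W'=gW_0$ is at distance $L>r+4\delta$ from $W$. Put $C'=\G_0\cap H_{W'}$ and $J=\langle C,C'\rangle$. Let $[x,x']$ be a shortest path from the carrier of $W$ to that of $W'$.

An alternating word $c_1c_1'c_2\cdots$ in $C$ and $C'$ determines a broken geodesic through $c_1x,\,c_1x',\,c_1c_1'x',\,c_1c_1'x,\dots$. It can be started anywhere in the carrier of $W$ and ended anywhere in the last carrier. Its Gromov products vanish, because $x$ and $x'$ are the projections of each other to convex subcomplexes. Its interior segments are longer than $4\delta$ by (d). By Lemma \ref{lem:broken}, $J$ is quasiconvex. Moreover $d(W,jW)>r$ for $j\in J\sm C$, and $d(W,jW')>r$ for all $j\in J$.

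As in (1), the separability of $J$ shows that these inequalities persist with $JN$ in place of $J$, for $N<\G_0$ sufficiently deep. Let $\pi_1(Z)=JN$. The image $V'$ of $W'$ is a root. Neither $V$ nor $V'$ separates $Z$, so if their union did, we would have $[V]=\pm[V']$. Applying the transfer would give $k[s(V)]=\pm[V_0]$ with $k\geq2$, which is impossible since $[V_0]$ is primitive.
\end{proof}

\begin{lemma}\label{lem:assemble}
Let $\mathcal Y$ be a finite set of connected finite covers of $X$ with wrapped markings, and let $r\geq0$. Let $d_0$ be the greatest common divisor of $|D|$ and the degrees of the members of $\mathcal Y$. Then every sufficiently large multiple of $d_0$ is the degree of a connected cover $Y\#_VZ$, where $(Y,V)$ is a disjoint union of copies of members of $\mathcal Y$ and $V$ is $r$-spaced in the neck $Z$.
\end{lemma}

\begin{proof}
For each component of each marking, choose a neck as in Lemma \ref{lem:neck}(2). Given $(Y,V)$, take one such neck for each component of $V$, and any number of copies of $X_0$. Cut all of these along their roots and glue them in a cycle. This gives a connected neck $Z$ for $V$. A path of length at most $r$ starting at $V$ does not reach a root, so $V$ is $r$-spaced in $Z$.

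The degrees obtained are the non-negative integer combinations of $|D|$ and of one number for each member of $\mathcal Y$, congruent modulo $|D|$ to the degree of that member. (We may require each member to be used at least once.) These combinations include all large multiples of $d_0$.
\end{proof}

To produce wrapped markings we use a second subgroup. We call $(\G_0,\G_1)$ an \emph{$R$-clean pair} if both groups are $R$-clean, $\G_1<\G_0$, and $\G_1\cap H_{W_0}\neq\G_0\cap H_{W_0}$. Every $R$-clean $\G_0$ belongs to such a pair, since $H_{W_0}$ is infinite and $\G$ is residually finite. A marking relative to $\G_1$ whose walls lie in $\G W_0$ is a wrapped marking relative to $\G_0$.

\section{Special covers of prescribed degree}\label{sec:special}

In this section we use Theorem \ref{thm:E} to construct the covers on which the rest of the paper is based. We then prove Theorem \ref{thm:B}.

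\subsection{Covers of degree prime to $\ell$}
Let $w$ be the sum of the widths of the groups $H_W$, over representatives of the orbits of walls. By Theorem \ref{thm:E}(1), for every closed pro-$\ell$ subgroup $S<\wh\G$,
\begin{equation}\label{eq:few}
S\cap\ov{H_W}\neq1\quad\text{for at most $w$ walls $W$.}
\end{equation}
An \emph{$R$-chain} is a sequence of walls in which consecutive terms are at distance at most $R$.

\begin{proposition}\label{prop:sylow}
Let $\ell$ be a prime, $R\geq0$, and $\G_1<\G$ a finite index normal subgroup. There are a subgroup $\G'<\G$ of finite index prime to $\ell$, and a $\G'$-invariant partition of the walls into \emph{good} and \emph{bad} ones, such that:
\begin{enumerate}
\item[(S1)] every geodesic edge path of length $w+1$ crosses a good wall;
\item[(S2)] if $W,W'$ are good, $\gamma\in\G'$, $d(W,W')\leq R$ and $d(W,\gamma W')\leq R$, then $\gamma\in\G_1$;
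\item[(S3)] every wall within distance $R$ of $W_0$ is good, and if $\gamma\in\G'$ and some $R$-chain joins $W_0$ to $\gamma W_0$ in at most four steps, then $\gamma\in\G_1$;
\item[(S4)] the image of $\G'$ in $\G/\G_1$ is an $\ell$-group.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A$ be the set of $\gamma\in\G$ such that an $R$-chain joins $W_0$ to $\gamma W_0$ in at most four steps. By \eqref{eq:cosets}, $A$ is a thin product set. It contains $H_W$ whenever $d(W,W_0)\leq R$. By Theorem \ref{thm:E}(3), some Sylow $\ell$-subgroup $S<\wh\G$ satisfies $S\cap\ov A=\{1\}$.

Let $h$ bound the heights of the wall stabilizers, and put $m=h!$. The set $\{a^m:a\in\wh\G\sm\ov{\G_1}\}$ is compact, and by (F2) it does not contain $1$. Choose a finite index normal subgroup $\G_2<\G_1$ whose closure avoids this set.

For an open normal subgroup $U<\ov{\G_2}$ of $\wh\G$, the open subgroup $SU$ has index prime to $\ell$. Call a wall $W$ \emph{$U$-bad} if
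\[ SU\cap\ov{H_W}\not\subset\ov{\G_2}. \]
The set of $U$-bad walls is invariant under $\G\cap SU$.

We claim that, for small $U$, no geodesic edge path of length $w+1$ crosses only $U$-bad walls. Otherwise there are $U_i\to1$, a fixed path crossing walls $W^0,\dots,W^w$, and elements $g_i\in\G$ such that every $g_iW^j$ is $U_i$-bad. So there are elements
\[ a_{ij}\in\big(g_i^{-1}SU_ig_i\cap\ov{H_{W^j}}\big)\sm\ov{\G_2}. \]
After passing to a subsequence, $g_i\to y$ in $\wh\G$, and the $a_{ij}$ converge to non-trivial elements of $y^{-1}Sy\cap\ov{H_{W^j}}$. This contradicts \eqref{eq:few}.

Fix $U$ as in the claim, and so small that $SU\cap\ov A\subset\ov{\G_2}$. Declare the $U$-bad walls to be bad and the others to be good. For any open normal subgroup $U'<U$ of $\wh\G$, the group $\G'=\G\cap SU'$ satisfies (S1), (S3) and (S4).

Suppose that (S2) fails for a sequence $U_i'\to1$. There are finitely many orbits of pairs of walls at distance at most $R$. So we may assume that it fails for good walls $g_iW,g_iW'$ and elements $\gamma_i$, with $W,W'$ fixed. We may also assume that $g_i\to y$ and $g_i^{-1}\gamma_ig_i\to a$. Then $a\in y^{-1}Sy\sm\ov{\G_1}$, and by \eqref{eq:cosets} we have $a\in\ov{H_W}\,g\,\ov{H_{W'}}$ for some $g\in\G$. By Theorem \ref{thm:E}(2), $a^m$ lies in $\ov{H_W}$ or in $\ov{H_{W'}}$, say in the former. Also $a^m\notin\ov{\G_2}$. For large $i$ we have $g_i\in Uy$, so $g_ia^mg_i^{-1}\in SU\cap\ov{H_{g_iW}}$. Thus $g_iW$ is bad, a contradiction.
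\end{proof}

Suppose that $\G_1$ is $R$-clean. By (S2) with $W'=W$ and Definition \ref{def:clean}(a), every good hyperplane of $\wt X/\G'$ is $R$-spaced and lifts to $\wt X/\G_1$. So it underlies a marking relative to $\G_1$. On the image of $W_0$ we always use the lift induced by $W_0\subset\wt X$.

\subsection{Proof of Theorem \ref{thm:B}}
We first show that (S1) and (S2) suffice for specialness.

\begin{lemma}\label{lem:criterion}
Let $\G_0$ be $R$-clean with $R>w$. Let $\G'<\G$ be a finite index subgroup with an invariant set of good walls satisfying \textup{(S1)}, and satisfying \textup{(S2)} with $\G_0$ in place of $\G_1$. Then $\G'$ is compact special.
\end{lemma}

\begin{proof}
Let $\wt X'$ be the restriction quotient of $\wt X$ associated to the good walls \cite{CS}. It is a $\mathrm{CAT}(0)$ cube complex whose hyperplanes are the good walls, with the same crossing and separation relations, and the map $\wt X\to\wt X'$ is onto. By (S1) this map is a quasi-isometry. Hence $\G'$ acts properly and cocompactly on $\wt X'$, and the action is free because $\G'$ is torsion-free.

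If two hyperplanes of $\wt X'$ have intersecting carriers, then no good wall separates them. By (S1), their distance in $\wt X$ is at most $w$. So if $\gamma\in\G'$ and the carriers of $W$ and $\gamma W$ meet in $\wt X'$, then $\gamma\in\G_0$ by (S2), and $\gamma$ preserves the half-spaces of $W$ by (a). The hyperplanes of $\wt X'/\G'$ are therefore embedded, two-sided and free of self-osculation. If $W$ and $W'$ osculate in $\wt X'$ and $W$ crosses $\gamma W'$, then again $\gamma\in\G_0$, contradicting (b). So there is no inter-osculation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The statement is clear for non-trivial free groups. Otherwise let $R=w+1$ and choose an $R$-clean pair $(\G_0,\G_1)$. For each prime $\ell$ dividing $|D|$, let $Y_\ell$ be the cover given by Proposition \ref{prop:sylow}, marked by the image of $W_0$. By Lemma \ref{lem:assemble}, every sufficiently large integer is the degree of a connected cover $Y^*=Y\#_VZ$, where $Y$ is a disjoint union of copies of the $Y_\ell$.

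By (S3), the bad hyperplanes of $Y$ are at distance greater than $R$ from $V$, so they are also hyperplanes of $Y^*$. Call them bad, and call all other hyperplanes of $Y^*$ good. A path of length $w+1$ that crosses a bad hyperplane stays in $Y\sm V$. Hence (S1) holds in $Y^*$.

Let $\gamma\in\pi_1(Y^*)$ satisfy the hypotheses of (S2). It is represented by a closed edge path $\lambda$ made of two paths in carriers of good hyperplanes, alternating with two paths of length at most $R$. We must show that $\lambda$ lifts to a closed path in $X_0$.

If $\lambda$ crosses no seam, then it lies in $Z$, which covers $X_0$, or in some $Y_\ell$, where (S2) applies. Otherwise, cut $\lambda$ at the seams into arcs with endpoints on $V$. It suffices to show that each arc, from $p$ to $q$ say, lifts to a path in $X_0$ from $s(p)$ to $s(q)$. For arcs in $Z$ this holds by the definition of a neck. An arc in $Y_\ell$ runs along at most three hyperplanes. It therefore gives an $R$-chain of at most four steps from $W_0$ to a $\pi_1(Y_\ell)$-translate of $W_0$, and (S3) gives the required lift.

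By Lemma \ref{lem:criterion}, $\pi_1(Y^*)$ is compact special.
\end{proof}

\section{Negatively curved smoothings}\label{sec:smooth}

In this section we prove Theorem \ref{thm:A}. Let $M=\Hy^n/\G$ be as in its statement, and fix $0<\epsilon<1$. A metric is \emph{pinched} if its sectional curvatures lie in $(-1-\epsilon,-1+\epsilon)$. After rescaling, it suffices to produce pinched metrics for every $\epsilon$. We work by induction along a hierarchy, so we need to consider manifolds with boundary.

\subsection{Smoothings and metrics at infinity}
Let $N$ be a compact smooth $n$-manifold, possibly with boundary, and let $K\subset N$ be a compact polyhedron. Let $T$ be the $n$-th Postnikov stage of $\TO$. It satisfies the hypotheses of Lemma \ref{lem:good}. Since $n\geq6$, smoothing theory \cite[Essays I and IV]{KS} gives the following.
\begin{itemize}
\item The smooth structures on $N$ that are standard near $K$, up to concordance relative to $K$, are classified by $[(N,K),(T,*)]$. This is natural for open embeddings and covering maps.
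\item Concordant smooth structures are diffeomorphic.
\end{itemize}

Call $\G_0$ \emph{admissible} if every class $\theta\in[M,T]$ is a composite $M\to BD\xrightarrow{\beta}T$ with $\beta$ pointed. By Lemma \ref{lem:good}, sufficiently deep subgroups are admissible.

A metric on the interior of $N$ is \emph{asymptotically hyperbolic} if it has the form $\rho^{-2}\bar g$, where $\rho$ is a boundary defining function, $\bar g$ is a smooth metric on $N$, and $|d\rho|_{\bar g}=1$ on $\partial N$. This condition is local and independent of $\rho$, and it is convex in the inverse metric.

For a quasiconvex subgroup $Q<\G$ with limit set $\Lambda Q$, put
\[ \ov M_Q=(\ov{\Hy}{}^n\sm\Lambda Q)/Q. \]
This is a compact smooth manifold, and its hyperbolic metric is asymptotically hyperbolic. A class $\theta\in[M,T]$ pulls back to a class $\theta_Q\in[\ov M_Q,T]$.

\begin{definition}
The subgroup $Q$ is \emph{realized} if, for every $\theta\in[M,T]$, the manifold $\ov M_Q$ with a smooth structure in the class $\theta_Q$ has a pinched asymptotically hyperbolic metric.
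\end{definition}

Quasiconvex subgroups of an admissible $\G_0$ are realized, since then $\theta_Q=0$. Theorem \ref{thm:A} says that there are realized subgroups of every large index. The next lemma says that a pinched metric can be prescribed freely near infinity.

\begin{lemma}\label{lem:flex}
Let $g_1,g_2$ be asymptotically hyperbolic metrics on $N$, with $g_1$ pinched. Then there is a pinched asymptotically hyperbolic metric that equals $g_2$ near $\partial N$.
\end{lemma}

\begin{proof}
Write $g_i=\rho^{-2}\bar g_i$. Let $\chi_0\colon\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\eta>0$ put $\chi=\chi_0(\log\rho/\log\eta)$, and define
\[ \bar g^{-1}=(1-\chi)\bar g_1^{-1}+\chi\bar g_2^{-1},\qquad g=\rho^{-2}\bar g. \]
Then $g=g_1$ where $\rho\geq\eta$, and $g=g_2$ where $\rho\leq\eta^2$. For a $\bar g$-orthonormal pair $e_1,e_2$, the sectional curvatures are related by
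\[ K_g=\rho^2K_{\bar g}+\rho\big(\nabla^2\rho(e_1,e_1)+\nabla^2\rho(e_2,e_2)\big)-|d\rho|^2_{\bar g}. \]
In fixed coordinates, $\rho|\partial\chi|+\rho^2|\partial^2\chi|=O(1/|\log\eta|)$. So on $\{\rho\leq\eta\}$ the first two terms tend uniformly to $0$ as $\eta\to0$, and $|d\rho|_{\bar g}$ tends uniformly to $1$.
\end{proof}

\subsection{Gluing across long necks}
Fix a continuous equivariant quasi-isometry $f\colon\wt X\to\Hy^n$, and a number $a$ such that the $a$-neighborhood of its image is all of $\Hy^n$. For $P\subset\wt X$, let $\wh P$ be the closure in $\ov\Hy{}^n$ of the $a$-neighborhood of $f(P)$. If $\hs$ is a half-space with complement $\hs^*$, then $\wh\hs\cup\wh{\hs^*}=\ov\Hy{}^n$.

Images of half-spaces are uniformly quasiconvex. So we can fix $R>w$ such that $\wh{\hs_1}\cap\wh{\hs_2}=\emptyset$ whenever $\hs_1,\hs_2$ are disjoint half-spaces whose walls are at distance greater than $R$.

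A component of the complement of a union of hyperplanes in a finite cover of $X$ lifts to an intersection of open half-spaces. Its fundamental group is therefore a quasiconvex subgroup of $\G$. We say that the component is realized if this subgroup is.

\begin{proposition}\label{prop:glue}
Let $\G_0$ be admissible and $R$-clean. Let $(V,s)$ be an $R$-spaced marking of a finite cover $Y$, and let $V^*$ be a possibly empty union of other hyperplanes. Suppose that every component of $Y\sm(V\cup V^*)$ is realized. Then there is $r$ with the following property.

Let $Z$ be a neck in which $V$ is $r$-spaced. Let $V^{**}$ be a union of hyperplanes of $Y\#_VZ$ that contains no seam and meets $Y\sm V$ exactly in $V^*\sm V$. Then every component of $(Y\#_VZ)\sm V^{**}$ is realized.

The same $r$ works for any disjoint union of copies of components of $Y$.
\end{proposition}

\begin{proof}
Since $[M,T]$ is finite, we may fix one class $\theta$, represented by $\beta\colon BD\to T$.

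\emph{Step 1: a metric for each piece.} Let $P\subset\wt X$ be a lift of a component of $Y\sm(V\cup V^*)$, and let $A$ be its fundamental group, which acts cocompactly on the closure of $P$. For each wall $W$ over $V$ that meets this closure, let $\hs_W$ be the half-space of $W$ disjoint from $P$. The sets $\wh{\hs_W}$ are pairwise disjoint, because $V$ is $R$-spaced.

A sequence of distinct such half-spaces leaves every compact set. So the sets $\wh{\hs_W}$ have Euclidean diameters tending to zero. Each is adjacent to $P$, so they accumulate only on $\Lambda A$. It follows that
\[ \bigcup_W\wh{\hs_W}\sm\Lambda A \]
is closed in $\ov\Hy{}^n\sm\Lambda A$, and projects to a compact set $K^0\subset\ov M_A$.

The lift $s$ assigns to each $W$ an element of $D$, equivariantly under $A$. Extending this value over $\wh{\hs_W}$, we obtain a section over $K^0$ of the principal $D$-bundle on $\ov M_A$. The section extends to a compact polyhedral neighborhood $K$ of $K^0$. Let
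\[ c_P\colon(\ov M_A,K)\to(BD,*) \]
classify the bundle with this section.

Choose a smooth structure $\sigma_P$ on $\ov M_A$ that is standard near $K$ and is classified by $\beta\circ c_P$. Its absolute class is $\theta_A$, so it carries a pinched asymptotically hyperbolic metric. By a partition of unity, it also carries an asymptotically hyperbolic metric that is the hyperbolic one near $K$. Lemma \ref{lem:flex} gives a pinched asymptotically hyperbolic metric $g_P$ for $\sigma_P$ that is hyperbolic on $K\sm B$, for some compact set $B$ in the interior of $\ov M_A$.

Let $E_P$ be the union of $B$ and the closure of $\ov M_A\sm K$. It is compact, and $(\sigma_P,g_P)$ is standard outside it. Let $\wt E_P$ be its preimage in $\ov\Hy{}^n\sm\Lambda A$. The preimage of $B$ is at bounded distance from $f(P)$, and the rest of $\wt E_P$ misses every $\wh{\hs_W}$. Hence there is $t$, which serves for all of the finitely many components, such that
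\begin{equation}\label{eq:support}
\wt E_P\subset\wh{N_t(\hs_W^*)}\quad\text{for every }W.
\end{equation}
Here $N_t$ denotes the $t$-neighborhood. Choose $r\geq R$ such that $\wh{N_t(\hs_1)}\cap\wh{N_t(\hs_2)}=\emptyset$ whenever $\hs_1,\hs_2$ are disjoint half-spaces whose walls are at distance greater than $r$.

\emph{Step 2: transplanting.} Let $\Omega\subset\wt X$ be a lift of a component of $(Y\#_VZ)\sm V^{**}$, with fundamental group $Q$. The walls over the seams cut $\Omega$ into a tree of pieces. These alternate between \emph{old} pieces, which are $\G$-translates of the sets $P$ above, and \emph{new} pieces, which come from $Z$. We transport the data of Step 1 to each old piece.

Let $P\neq P'$ be old pieces. Let $W$ be the seam of $P$ facing $P'$, and let $W'$ be the seam of $P'$ facing $P$. The first new piece between them is bounded by $W$ and by another wall over $V\subset Z$. That wall equals $W'$ or separates $W$ from $W'$, so $d(W,W')>r$. By \eqref{eq:support}, $\wt E_P$ and $\wt E_{P'}$ are disjoint.

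Moreover $\Omega\subset P\cup\bigcup_W\ov{\hs_W}$, so $\Lambda Q\subset\Lambda A\cup\bigcup_W\wh{\hs_W}$. Thus $\wt E_P$ misses $\Lambda Q$. The group $Q$ permutes the old pieces with finitely many orbits, and the stabilizer of $P$ is $A$. It follows that the compact sets $E_P$, one for each orbit, embed disjointly in $\ov M_Q$, together with small neighborhoods.

Use $(\sigma_P,g_P)$ on these neighborhoods, and the standard structure and hyperbolic metric elsewhere. This gives a smooth structure $\sigma$ on $\ov M_Q$ with a pinched asymptotically hyperbolic metric.

\emph{Step 3: the class of $\sigma$.} By naturality, $\sigma$ is classified by $\beta\circ c$, where $c\colon\ov M_Q\to BD$ equals $c_P$ on $E_P$ and is constant elsewhere. We compute $c$ after composing with the homotopy equivalence $\Omega/Q\to\ov M_Q$ induced by $f$.

For each old piece $P$, every other piece lies in some $\hs_W$, and $c_P$ is constant on $\wh{\hs_W}$. So $c\circ f$ is constant on the new pieces. On an old piece $P$ it equals $c_P\circ f$, which classifies the $D$-bundle together with the section $s$ along the seams. The covering $Z\to X_0$ extends $s$ over the new pieces. Hence $c\circ f$ classifies the pullback of $X_0\to X$, and $\sigma$ has class $\theta_Q$.

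The number $r$ was chosen in Step 1, which gives the last assertion.
\end{proof}

\subsection{Keeping the hierarchy}
Grafting along one marking changes the hyperplanes that cross it. The next lemma shows that they remain suitable for later steps.

\begin{lemma}\label{lem:keep}
Let $\G_1$ be $R$-clean. Let $V$ and $U$ be $R$-spaced markings of $Y$ relative to $\G_1$, with no common hyperplane. Let $Z$ be the disjoint union of necks for the components of $V$, chosen as in Lemma \ref{lem:neck}\textup{(1)} with $r\geq R$. Let $U'$ be the union of the hyperplanes of $Y\#_VZ$ that extend $U\sm V$. Then $U'$ meets $Y\sm V$ exactly in $U\sm V$, and it underlies an $R$-spaced marking relative to $\G_1$.
\end{lemma}

\begin{proof}
For each component $L$ of $U\cap V$, let $F_L$ be the hyperplane of $Z$ that crosses $V$ along $L$. Consider one neck, with $W$ and $C$ as in Lemma \ref{lem:neck}. Let $W_1,W_2$ be walls crossing $W$, and let $\gamma$ belong to the fundamental group of the neck.

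If $W_1=\gamma W_2$, then $d(W_1,cW_2)\leq R$ for some $c\in C$, and $W_1=cW_2$ by Definition \ref{def:clean}(a). Thus $F_L\cap V=L$. Next, suppose that $W_1,W_2$ lie over $U$ and $d(W_1,\gamma W_2)\leq R$. Then $d(W_1,cW_2)\leq R$ for some $c\in C$, so $W_1=cW_2$ because $U$ is $R$-spaced. Now (a) gives $W_1=\gamma W_2$. Thus the $F_L$ are distinct and their union is $R$-spaced in $Z$. Consequently
\[ U'=(U\sm V)\cup\bigcup_L(F_L\sm L), \]
together with two copies of each $L$.

On $L$, the given lifts of $U$ and $V$ to $\wt X/\G_1$ differ by a deck transformation. Composing $Z\to\wt X/\G_1$ with that transformation extends the lift of $U$ over $F_L$. So $U'$ lifts.

Finally, suppose that two distinct walls over $U'$ are joined by a shortest path of length at most $R$. If the path crosses no seam, we contradict the spacing of $U$ in $Y$ or of $\bigcup F_L$ in $Z$. Otherwise it crosses exactly one seam, since $V$ is $R$-spaced in both $Y$ and $Z$, and this seam separates the two walls. The wall on the side of $Z$ lies over some $F_L$. It is within distance $R$ of the seam and does not cross it, whereas one of its $\G_1$-translates does. This contradicts Definition \ref{def:clean}(b).
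\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Choose an $R$-clean pair $(\G_0,\G_1)$ with $\G_0$ admissible. Then $\G_1$ is also admissible. Let $\ell$ be a prime dividing $|D|$, and let $Y^k$ be the cover given by Proposition \ref{prop:sylow}. Let $V_1,\dots,V_k$ be its good hyperplanes, with $V_1$ the image of $W_0$.

By downward induction on $j$, we construct connected covers $Y^j$ of degree prime to $\ell$ with the following property:
\begin{quote}
$Y^j$ has $R$-spaced markings $V_1^j,\dots,V_j^j$ relative to $\G_1$, no two sharing a hyperplane. The walls over $V_1^j$ lie in $\G W_0$, and every component of $Y^j\sm(V_1^j\cup\dots\cup V_j^j)$ is realized.
\end{quote}
For $j=k$, condition (S1) shows that the complementary components lift to bounded sets. Their fundamental groups are trivial, hence realized.

Given $Y^j$ with $j\geq2$, apply Proposition \ref{prop:glue} to $\G_1$, with $V=V_j^j$ and $V^*=V_1^j\cup\dots\cup V_{j-1}^j$. With the resulting $r$, graft necks as in Lemma \ref{lem:keep}, and call the result $Y^{j-1}$. That lemma provides the markings $V_i^{j-1}$ for $i<j$, and Proposition \ref{prop:glue} shows that their complementary components are realized. The necks cover $\wt X/\G_1$, so their degrees are divisible by $\ell$. This completes the induction.

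Put $Y_\ell=Y^1$. Its marking $V_1^1$ is wrapped relative to $\G_0$, and its complementary components are realized. Now apply Proposition \ref{prop:glue} to $\G_0$ and to the disjoint union of the $Y_\ell$, with $V^*$ empty, to obtain a number $r$. For this $r$ and $\mathcal Y=\{Y_\ell\}$, we have $d_0=1$ in Lemma \ref{lem:assemble}. That lemma gives connected covers of every sufficiently large degree, and by Proposition \ref{prop:glue} their fundamental groups are realized. The corresponding covers of $M$ are the required ones. \qed

\section{Applications}\label{sec:app}

In this section we prove Corollary \ref{cor:exotic} and Theorems \ref{thm:C} and \ref{thm:D}. We use the transfer in the following standard form. If $p$ is a $d$-sheeted cover of a finite complex and $E$ is a cohomology theory, then the kernel of $p^*$ on $E^*$ is annihilated by a power of $d$. Indeed, composing $p^*$ with the transfer gives multiplication by $d$ on the second page of the Atiyah--Hirzebruch spectral sequence.

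\subsection{Exotic covers}

\begin{proof}[Proof of Corollary \ref{cor:exotic}]
By topological rigidity \cite{FJ2}, $N$ is $M$ with another smooth structure. Its class $\theta$ is non-zero because $N$ is not diffeomorphic to $M$. Let $M'\to M$ be given by Theorem \ref{thm:A}, and let $N'$ be the corresponding cover of $N$. Then (1) holds. The group $[M,\TO]$ is annihilated by $m_n$, so the class of $N'$ is non-zero by the transfer.

For (2) we argue as in \cite{FJ1}. If $N'$ were diffeomorphic to a hyperbolic manifold, Mostow rigidity would give a diffeomorphism $M'\to N'$ homotopic to the identity. By topological rigidity of $M'\times[0,1]$ relative to the boundary \cite{FJ2}, this diffeomorphism would be topologically pseudo-isotopic to the identity. The smooth structure of $N'$ would then be concordant to the standard one.
\end{proof}

\subsection{Towers and stable parallelizability}
Let $e$ be the order of the class of $TM$ in $\wt{KO}(M)$. It is finite by \cite{Su} and the transfer. If a cover of degree $d$ is stably parallelizable, then $e$ divides a power of $d$. This proves the first assertion of Theorem \ref{thm:D}. It also proves the last assertion of Theorem \ref{thm:C}, on taking $\ell$ to be a prime factor of $e$, or $m=e$.

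\begin{proof}[Proof of Theorem \ref{thm:C}]
(1) Let $\G=\pi_1(M)$, let $S<\wh\G$ be a Sylow $\ell$-subgroup, and let $(U_i)$ be a decreasing basis of open normal subgroups. The groups $\G\cap SU_i$ define a tower of covers of degrees prime to $\ell$.

A finitely generated linear group in characteristic zero is virtually residually a finite $q$-group for all but finitely many primes $q$ \cite[Theorem 4.7]{We}. Take such a prime $q\neq\ell$. If $\gamma\neq1$, then for large $i$ the order of $\gamma$ in $\wh\G/U_i$ is divisible by $q$, so no conjugate of $\gamma$ lies in $SU_i$. Since $M$ has finitely many closed geodesics of bounded length, the injectivity radius tends to infinity.

(2) By Theorem \ref{thm:B}, there is a cover $M_1$ of degree prime to $m$ whose fundamental group embeds in a right-angled Artin group. This group is residually torsion-free nilpotent \cite{DK}, hence residually a finite $q$-group for every prime $q$. Take $q$ not dividing $m$. The lower exponent-$q$ central series of $\pi_1(M_1)$ has trivial intersection and gives the tower.
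\end{proof}

With $\ell=2$, every non-zero Stiefel--Whitney class of $M$ stays non-zero along the tower. In particular, no cover in the tower is spin if $M$ is not.

\begin{proof}[Proof of Theorem \ref{thm:D}]
It remains to prove the converse. Let $B$ be the $n$-th Postnikov stage of $B\mathrm{O}$, where $n=\dim M$. Let $T'$ be the base component of the homotopy fiber of multiplication by $e$ on $B$. Its homotopy groups are finite and annihilated by $e^2$. The stable tangent bundle lifts to a pointed map $M\to T'$. By Lemma \ref{lem:good}, we can choose a $0$-clean pair $(\G_0,\G_1)$ such that this map factors through a pointed map $\beta\colon BD\to T'$.

For each prime $\ell$ that divides $|D|$ but not $e$, let $Y_\ell$ be given by Proposition \ref{prop:sylow}, marked by the image $V$ of $W_0$. By (S4), the $D$-bundle over $Y_\ell$, with its section over $V$, is classified by a map $(Y_\ell,V)\to(BD_\ell,*)$, where $D_\ell<D$ is an $\ell$-group.

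Consider a cover $Y\#_VZ$ given by Lemma \ref{lem:assemble}. The section extends over $Z$, so the classifying map of its $D$-bundle factors through $\bigvee_\ell BD_\ell\to BD$. The restriction of $\beta$ to each $BD_\ell$ is null-homotopic, since $\wt H^*(BD_\ell;\pi_*T')=0$. So the corresponding cover of $M$ is stably parallelizable. Every prime factor of the number $d_0$ in Lemma \ref{lem:assemble} divides $e$, so $d_0$ divides a power of $e$.
\end{proof}

\begin{remark}
Further examples for Theorem \ref{thm:C} come from the conjecture at the end of \cite[Section 6]{BRR}, which has a short proof. It asserts that $p_i(\wh{\mathsf{LS}}_n)\neq0$ modulo $2$ for $n\geq8i$, where $\wh{\mathsf{LS}}_n$ is the orientable double cover of the Lee--Szczarba flat manifold $\mathsf{LS}_n$. In the generators $\gamma_0,\dots,\gamma_{a+b-1}$ of $\pi_1(\mathsf{LS}_{a+b})$ given there, replacing $\gamma_a$ by $\gamma_a^2$ exhibits $\mathsf{LS}_a\times\mathsf{LS}_b$ as a cover of $\mathsf{LS}_{a+b}$. Hence the product of $(\wh{\mathsf{LS}}_8)^i$ with a torus covers $\wh{\mathsf{LS}}_n$. On this product, $w_{2i}^2$ has the K\"unneth component $w_2^2\times\dots\times w_2^2$. This is non-zero, because $w_2(\wh{\mathsf{LS}}_8)^2\neq0$ by the computation in \cite{BRR}.
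\end{remark}

\section{Sylow subgroups in general position}\label{sec:sylow}

In this last section we prove Theorem \ref{thm:E}. Call $a\in\wh\G$ \emph{full} if the closed subgroup that it generates maps onto $\wh\Z$. No element of a pro-$\ell$ subgroup is full. Non-trivial elements of $\G$ are full by (F1), because cyclic subgroups are quasiconvex. The proof consists of showing that many other elements are full.

\subsection{Cyclic products}
Let $H_1,\dots,H_k$ be quasiconvex subgroups and let $g_1,\dots,g_k\in\G$, with indices taken modulo $k$. Put
\[ E_i^+=H_i\cap g_iH_{i+1}g_i^{-1},\qquad E_{i+1}^-=g_i^{-1}E_i^+g_i. \]
These subgroups are quasiconvex, being intersections of quasiconvex subgroups.

\begin{lemma}\label{lem:cycle}
Let $h_i\in\ov{H_i}$, and suppose that $h_i\notin\ov{E_i^-}\,H_i\,\ov{E_i^+}$ for every $i$. Then $a=h_1g_1\cdots h_kg_k$ is full.
\end{lemma}

\begin{proof}
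We construct a quasiconvex subgroup $J$ with $a\in\ov J$, and a homomorphism $J\to\Z$ whose continuous extension sends $a$ to $1$.

Fix a word metric and a large number $L$. By hypothesis, the compact set $\ov{E_i^-}h_i\ov{E_i^+}$ contains no element of $H_i$. Also $E_i^\pm$ is separable. So there is a finite index normal subgroup $N<\G$ such that, for every $i$ and every $z\in H_i$ with $|z|\leq L$,
\begin{equation}\label{eq:long}
z\notin\ov{E_i^-}\,h_i\,\ov{E_i^+}\,\ov N,\qquad\text{and}\qquad z\in E_i^\pm N\ \Longrightarrow\ z\in E_i^\pm.
\end{equation}
Put $N_i=H_i\cap N$, and choose $u_i\in H_i$ with $h_i\in\ov{N_i}u_i$.

Consider the graph of groups whose underlying graph is a cycle of length $k$, with vertex groups $N_i$. The group of the edge from $i$ to $i+1$ is $E_i^+\cap N$. It is included in $N_i$ by $x\mapsto u_ixu_i^{-1}$, and in $N_{i+1}$ by $x\mapsto g_i^{-1}xg_i$. Let $\Pi$ be the fundamental group, based at the vertex $1$. Sending the $i$-th edge to $u_ig_i$ defines a homomorphism $\Pi\to\G$. Let $J$ be its image. We claim that for large $L$ this homomorphism is injective and $J$ is quasiconvex.

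A reduced loop with $s$ edges maps to a product $v_0c_1v_1\cdots c_sv_s$. Here each $c_j$ is some $g_i^{\pm1}$, and each $v_j$ lies in the group $H_i$ of the corresponding vertex. For $1\leq j\leq s-1$, the syllable $v_j$ is of one of the following types.
\begin{itemize}
\item It lies in $N_iu_i$ or in its inverse, if the loop passes through the vertex.
\item It lies in $N_i\sm E_i^-$ or in $N_i\sm E_i^+$, if the loop turns back along the edge before or after the vertex, respectively.
\end{itemize}
At each letter $c=c_j$, between syllables in $H$ and $H'$, we allow the move
\[ v_{j-1}\,c\,v_j\ \longmapsto\ (v_{j-1}x)\,c\,(c^{-1}x^{-1}c\,v_j),\qquad x\in H\cap cH'c^{-1}. \]
These moves do not change the product. They multiply each interior syllable on the left and on the right by elements of the adjacent groups $E_i^\pm$. By \eqref{eq:long}, the interior syllables have length greater than $L$ after any sequence of moves.

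Perform moves until $\sum|v_j|$ is minimal. Let $t$ be the Gromov product $(v_{j-1}^{-1}\,|\,cv_j)_1$. By quasiconvexity, some point at distance $t$ from $1$ on the geodesic $[1,v_{j-1}^{-1}]$ is uniformly close to $[1,cv_j]$, to $H$ and to $cH'c^{-1}$. It is therefore uniformly close to an element $x\in H\cap cH'c^{-1}$. The move by $x$ shortens each of the two syllables by at least $t-\kappa$, for a constant $\kappa$ depending only on the $H_i$ and $g_i$. By minimality, $t\leq\kappa$. Note that $\kappa$ is independent of $L$.

For $L$ large, Lemma \ref{lem:broken} therefore applies to the points $x_0=1$ and $x_j=v_0c_1\cdots v_{j-1}$, $1\leq j\leq s+1$. It shows that the product is non-trivial if $s\geq2$. A loop with $s=1$ has a reduced square with $s=2$, and the vertex groups inject. So $\Pi\to J$ is an isomorphism.

Each segment $[x_j,x_{j+1}]$ stays uniformly close to a coset $yp_iH_i$, where $y\in J$ and $p_i=u_1g_1\cdots u_{i-1}g_{i-1}$. These cosets lie in a bounded neighborhood of $J$, because $p_iN_ip_i^{-1}<J$ and $N_i$ has finite index in $H_i$. By Lemma \ref{lem:broken} again, $J$ is quasiconvex. This proves the claim.

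The winding number around the cycle is a homomorphism $J\to\Z$. By (F1) it extends continuously to $\ov J\cong\wh J\to\wh\Z$. The element $a$ is a limit of products $n_1u_1g_1\cdots n_ku_kg_k$ with $n_i\in N_i$, and these have winding number $1$. So $a$ maps to $1$, and $a$ is full.
\end{proof}

\subsection{Proof of parts (1) and (2)}
For (1), suppose that $H_1\cap H_2=1$, and let $h_i\in S\cap\ov{H_i}$ be non-trivial. Then $h_i\notin H_i$, since non-trivial elements of $\G$ are full. By Lemma \ref{lem:cycle} with $k=2$ and $g_1=g_2=1$, the element $h_1h_2\in S$ is full, which is impossible.

For (2), write $a=h_1gh_2$, and apply Lemma \ref{lem:cycle} with $k=2$, $g_1=g$ and $g_2=1$. As $a$ is not full, the hypothesis fails for some $i$. If it fails for $i=1$, then
\[ h_1\in\ov{H_1\cap H_2}\;H_1\;\ov{H_1\cap gH_2g^{-1}}, \]
so $a\in\ov{H_2}\,\G\,\ov{H_2}$. If it fails for $i=2$, then in the same way $a\in\ov{H_1}\,\G\,\ov{H_1}$. So we may assume that $H_1=H_2=H$.

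We claim that for every $r\geq0$ the element $a$ is conjugate under $\ov H$ to an element $b_rg_r$, where
\[ g_r\in\G,\qquad b_r\in\ov{K_r},\qquad K_r=\bigcap_{i=0}^rg_r^{-i}Hg_r^i. \]
This is clear for $r=0$. For the inductive step, note that $\ov{K_r}$ fixes the cosets $g_r^{-i}\ov H$ for $0\leq i\leq r$. By induction on $i$, it follows that
\begin{equation}\label{eq:fix}
(zg_r)^{-i}\,\ov H=g_r^{-i}\,\ov H\qquad\text{for all }z\in\ov{K_r}\text{ and }0\leq i\leq r+1.
\end{equation}

Apply Lemma \ref{lem:cycle} with $k=1$ to $K_r$ and $g_r$. Here $E^-=\bigcap_{i=0}^{r+1}g_r^{-i}Hg_r^i$ and $E^+=g_rE^-g_r^{-1}$. Since $b_rg_r$ is not full, we have $b_rg_r=x\,(zg_r)\,x'$ with $z\in K_r$ and $x,x'\in\ov{E^-}$. Put $g_{r+1}=zg_r$ and $b_{r+1}=x'x$. By \eqref{eq:fix} and the separability of $H$, we have $K_{r+1}=E^-$. This proves the claim.

Now take $r=h$. If the $h+1$ cosets $g_r^{-i}H$, $0\leq i\leq h$, are distinct, then $K_r$ is finite, hence trivial. In that case $a$ is conjugate to an element of $\G$, so $a=1$. Otherwise $g_r^{-j}H=H$ for some $1\leq j\leq h$. Then \eqref{eq:fix} with $z=b_r$ gives $(b_rg_r)^j\in\ov H$, and so $a^j\in\ov H$. \qed

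\subsection{Proof of part (3)}
We first replace products of subgroups by cosets.

\begin{lemma}\label{lem:join}
A thin product set is contained in a finite union of cosets $Jg$, where each $J$ is a quasiconvex subgroup of infinite index.
\end{lemma}

\begin{proof}
By conjugation and induction on the number of factors, it suffices to treat $Q_1Q_2$. Let $E=Q_1\cap Q_2$. If $E$ has finite index in $Q_1$ or $Q_2$, the statement is clear, so assume that it has infinite index in both.

Gitik \cite[Theorem 1]{Gi} gives a constant $L$ with the following property. If $E<Q_i'<Q_i$ are quasiconvex subgroups, and all their elements shorter than $L$ lie in $E$, then $\langle Q_1',Q_2'\rangle$ is quasiconvex and equals $Q_1'*_EQ_2'$. Since $E$ is separable, we can choose such subgroups $Q_i'$ of finite index in $Q_i$. We can also choose a proper finite index subgroup $Q_1''<Q_1'$ containing $E$.

The quasiconvex subgroup $J=Q_1''*_EQ_2'$ has infinite index in $Q_1'*_EQ_2'$, by normal forms. The set $Q_1Q_2$ is covered by finitely many sets $xJy=(xJx^{-1})xy$.
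\end{proof}

Let $A\subset J_1g_1\cup\dots\cup J_kg_k$ be as in Lemma \ref{lem:join}. Suppose that $x\in\G$ and that $x^{-1}Sx$ contains a non-trivial element of $\ov{J_i}g_i$. By part (2), a positive power of that element lies in $\ov{J_i}$. The power is non-trivial by (F2). Hence $S\cap\ov{xJ_ix^{-1}}\neq1$.

By part (1) and the finite width of $J_i$, this happens only for $x$ in finitely many cosets of $J_i$. By B.~H.~Neumann's lemma, $\G$ is not a finite union of cosets of subgroups of infinite index. So some $x\in\G$ satisfies $x^{-1}Sx\cap\ov A\subset\{1\}$. This completes the proof of Theorem \ref{thm:E}. \qed

\end{document}
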